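\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The bilinear maximal function]
{Sparse bounds for the bilinear maximal function in the full range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Calder\'on's bilinear maximal function maps $L^{p_1}\times L^{p_2}$ into $L^p$, $1/p=1/p_1+1/p_2$, for all $1<p_1,p_2\le\infty$ and in every dimension. This removes the restriction $p>2/3$ from Lacey's theorem. The result follows from a domination by positive sparse bilinear averages, which holds in the largest possible open range of exponents.

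We also obtain weighted inequalities, and we extend Bourgain's double recurrence theorem to all pairs of functions in $L^q$, $q>1$.
\end{abstract}

\maketitle

\section{Introduction}

The study of the bilinear maximal function
\begin{equation}\label{cald}
\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x+t)g(x-t)|\,dt
\end{equation}
goes back to A. Calder\'on, who conjectured that it is integrable when $f,g\in L^2(\R)$. Let $1<p_1,p_2\le\infty$ and $\frac1p=\frac1{p_1}+\frac1{p_2}$. For $p>1$, H\"older's inequality and the Hardy--Littlewood theorem show that \eqref{cald} maps $L^{p_1}\times L^{p_2}$ into $L^p$. M.~Lacey \cite{La} proved the same for $2/3<p\le1$, using the time-frequency analysis that he and C.~Thiele had developed for the bilinear Hilbert transform \cite{LT}. His theorem was extended to more general multilinear averages in \cite{DTT} and to variation norms in \cite{DOP}.

These works leave open the range $1/2<p\le2/3$. The method meets a real obstacle there, since the model sums on which it relies are unbounded for $p<2/3$ (see \cite{La}). I.~Assani and Z.~Buczolich \cite{AB2} reached this range for a much smaller operator, which keeps only the last term of each discrete average. For \eqref{cald} itself we know of no earlier bound with $p\le2/3$.

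We settle this problem in a more general setting. Fix real $n\times n$ matrices $a,b$ such that $a$, $b$ and $a-b$ are invertible, and put
$$
\cB(f,g)(x)=\sup_{r>0}\frac1{(2r)^n}\int_{[-r,r]^n}|f(x+at)g(x+bt)|\,dt .
$$

\begin{theorem}\label{main}
Let $1\le p_1,p_2\le\infty$ and $\frac1p=\frac1{p_1}+\frac1{p_2}$. The inequality
$$
\|\cB(f,g)\|_{L^p(\Rn)}\le C\|f\|_{L^{p_1}(\Rn)}\|g\|_{L^{p_2}(\Rn)}
$$
holds if and only if $p_1>1$ and $p_2>1$.
\end{theorem}

We follow the strategy that W.~Dami\'an, A.~Lerner and C.~P\'erez \cite{DLP} used for multilinear Calder\'on--Zygmund operators. A local estimate on each cube is converted into a bound by products of averages over a sparse family, and the norm inequalities are then proved for this positive model. The operator $\cB$ is more singular than those in \cite{DLP}, so larger averages are needed. Write $f_Q=\frac1{|Q|}\int_Qf$ and $\av f_{r,Q}=((|f|^r)_Q)^{1/r}$. Sparse families are defined in Section \ref{dyadic}.

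\begin{theorem}\label{sparse}
Let $1<r_1,r_2<\infty$ and $0<p<s<\infty$, and assume that
\begin{equation}\label{range}
\frac1{r_1}+\frac1{r_2}<1+\frac1s .
\end{equation}
Then for all measurable $f,g$ and $u\ge0$,
\begin{equation}\label{sp}
\int_{\Rn}\cB(f,g)^pu\le C\sup_{\cS}\sum_{Q\in\cS}\av f_{r_1,3Q}^p\av g_{r_2,3Q}^p\av u_{(s/p)',Q}|Q|,
\end{equation}
where $\cS$ runs over the sparse families of dyadic cubes. If $\frac1{r_1}+\frac1{r_2}>1+\frac1s$, then \eqref{sp} fails.
\end{theorem}

For $p=1$ and $r_3=s'$ this is a bound by trilinear sparse forms in the range $\sum_i1/r_i<2$. For comparison, A.~Culiuc, F.~Di Plinio and Y.~Ou \cite{CDO} proved such bounds for the bilinear Hilbert transform when $\sum_i1/\min(r_i,2)<2$. Their condition forces $1/r_1+1/r_2<3/2$, while \eqref{range} allows both $r_1$ and $r_2$ to be close to $1$.

Theorem \ref{sparse} yields a counterpart of the two-weight bound in \cite[Theorem 1.3]{DLP}.

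\begin{theorem}\label{weights}
Let $1<p_1,p_2<\infty$ and $\frac1p=\frac1{p_1}+\frac1{p_2}$. Let $t_0>p$, $t_1>p_1'$ and $t_2>p_2'$ be finite exponents with $\frac1{t_0}+\frac1{t_1}+\frac1{t_2}<1$. If the weights $u,v_1,v_2$ satisfy
$$
K=\sup_Q\,\av{u^{1/p}}_{t_0,Q}\av{v_1^{-1/p_1}}_{t_1,Q}\av{v_2^{-1/p_2}}_{t_2,Q}<\infty,
$$
then $\|\cB(f_1,f_2)\|_{L^p(u)}\le CK\|f_1\|_{L^{p_1}(v_1)}\|f_2\|_{L^{p_2}(v_2)}$.
\end{theorem}

Most of the work lies in the local estimate. Multiplying $a$ and $b$ by the same positive number does not change $\cB$, so we may assume that both matrices map $[-1,1]^n$ into itself. For a cube $Q$ of side $\ell_Q$, set
$$
A_Q(f,g)(x)=\frac{\chi_Q(x)}{(2\ell_Q)^n}\int_{[-\ell_Q,\ell_Q]^n}f(x+at)g(x+bt)\,dt .
$$

\begin{theorem}\label{local}
Let $\cF$ be a family of dyadic subcubes of a cube $P$. Let $0\le f,g\le1$ and $0<\alpha,\beta\le1$. Suppose that $f_J\le\alpha$ and $g_J\le\beta$ for every cube $J$ that contains a member of $\cF$. Then
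$$
\frac1{|P|}\int_P\sup_{Q\in\cF}A_Q(f,g)\le C\,\alpha\beta\,\log^5\frac2{\alpha\beta}.
$$
\end{theorem}

For a single scale, Fubini's theorem gives the bound $C\alpha\beta$. Thus the supremum over all scales costs only a power of a logarithm. When $\alpha=\beta$, the exponent $2/3$ corresponds to the bound $\alpha^{3/2}$.

The proof of Theorem \ref{local} has two independent steps. The first shows that, up to an error $\delta$, only $\delta^{-C}$ scales matter near a typical point. It uses the trigonometric polynomials from L.~Carleson's paper \cite{Car}, and it counts the scales at which their frequencies merge, as in the multi-frequency estimates of \cite{B1,DLTT}. The second step uses positivity instead of the Fourier transform, and shows that the number of scales enters only through its logarithm. We add a variable, as in the passage from three-term progressions to triangles in \cite{RS}, so that $f$ becomes a kernel tested against tensor products. We then majorize this kernel by a combination of product sets. The sets are chosen by a density increment argument, an idea taken from \cite{FK,KM,AFKLM}. Each product set is handled by two applications of the Fefferman--Stein inequality \cite{FS}. Neither Lacey's theorem nor any result of these papers is assumed.

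Our last result concerns ergodic averages. J.~Bourgain \cite{B2} proved the following statement for bounded $f$ and $g$, and Lacey's theorem extends it to $q>4/3$. It is false for $q=1$ by \cite{AB1}.

\begin{theorem}\label{ergodic}
Let $T$ be an invertible measure preserving transformation of a probability space, and let $a,b$ be distinct nonzero integers. If $f,g\in L^q$ for some $q>1$, then the averages
$$
\frac1N\sum_{k=1}^Nf(T^{ak}x)g(T^{bk}x)
$$
converge almost everywhere.
\end{theorem}

Two questions remain. Our second step depends on positivity, so it says nothing about the bilinear Hilbert transform for $p\le2/3$. Also, we do not know the best power of the logarithm in Theorem \ref{local}.

Section 2 contains notation and two lemmas. In Section 3 we deduce Theorems \ref{main}, \ref{sparse} and \ref{weights} from Theorem \ref{local}, which is proved in Section 4. Section 5 treats the ergodic averages.

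\section{Preliminaries}

Constants $C$ and $c$ depend only on $n,a,b$ and the Lebesgue exponents in the statement at hand. Cubes have sides parallel to the axes, and $\kappa Q$ is the cube with the same center as $Q$ and side $\kappa\ell_Q$. We write $M$ for the Hardy--Littlewood maximal operator and $M_rf=M(|f|^r)^{1/r}$.

\subsection{Dyadic cubes}\label{dyadic}
Let $\cD$ be the standard dyadic grid. For a cube $P$, let $\cD(P)$ consist of $P$ and the cubes obtained from it by successive bisection of the sides. A family $\cS\subset\cD$ is \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\cS$, with $|E_Q|\ge|Q|/2$.

The function $A_Q(f,g)$ depends only on the values of $f$ and $g$ on $3Q$. For $f,g\ge0$,
\begin{equation}\label{dyad}
\cB(f,g)\le2^n\sup_{Q\in\cD}A_Q(f,g).
\end{equation}
Since $a$ and $b$ are invertible,
\begin{equation}\label{triv}
A_Q(f,g)\le C\min(f_{3Q},g_{3Q})\qquad(0\le f,g\le1).
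\end{equation}

\subsection{A restricted maximal operator}
Call a family $\cQ$ of cubes \emph{increasing} if every cube containing a member of $\cQ$ belongs to $\cQ$. Let $M_\cQ\varphi(x)$ be the supremum of $\varphi_J$ over the cubes $J\in\cQ$ that contain $x$ in their interior. We need the following form of the Fefferman--Stein inequality.

\begin{lemma}\label{FSlem}
Let $\cQ$ be increasing, $0\le\varphi\le1$, $w\ge0$ integrable, and $0<\tau<1$. Then
$$
\int(M_\cQ\varphi)\,w\le\tau\int w+3^n\log\frac1\tau\int\varphi\,M_\cQ w .
$$
\end{lemma}

\begin{proof}
By Vitali's lemma, a compact subset of the open set $\{M_\cQ\varphi>t\}$ is covered by cubes $3J_i$, where the $J_i\in\cQ$ have disjoint interiors and $\varphi_{J_i}>t$. Since $3J_i\in\cQ$,
$$
w(3J_i)=3^n|J_i|\,w_{3J_i}\le\frac{3^n}t\int_{J_i}\varphi\,M_\cQ w .
$$
Hence $w(\{M_\cQ\varphi>t\})\le3^nt^{-1}\int\varphi\,M_\cQ w$. Integrate this over $\tau<t<1$, and use the trivial bound for $t\le\tau$.
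\end{proof}

\subsection{Majorization by product sets}

\begin{lemma}\label{rect}
Let $R_0$ be a cube in $\Rn\times\Rn$, and let $F:R_0\to[0,1]$ satisfy $F_{R_0}\le\alpha$. Let $l\ge1$ be an integer with $2^l\alpha\ge1$, and let $0<\gamma<1$. Then there are a function $e\ge0$ on $R_0$ and countable families $\cP_0,\dots,\cP_l$ of triples $\pi=(R_\pi,X_\pi,Z_\pi)$, where $R_\pi\in\cD(R_0)$ and $X_\pi\times Z_\pi\subset R_\pi$ is a product of measurable subsets of $\Rn$, with the following properties:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $|X_\pi||Z_\pi|\ge\gamma^j|R_\pi|$ for $\pi\in\cP_j$;
\item $\sum_{\pi\in\cP_j}|X_\pi||Z_\pi|\le2^{-j}|R_0|$ and $\int e\le2\gamma|R_0|$;
\item if $R\in\cD(R_0)$ and $\Phi(x,z)=\varphi(x)\psi(z)$ with $0\le\varphi,\psi\le1$, then
$$
\int_RF\Phi\le\sum_{j=0}^l2^{j+1}\alpha\sum_{\pi\in\cP_j:\,R_\pi\supset R}\ \int_{R\cap(X_\pi\times Z_\pi)}\Phi+\int_Re .
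$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cP_0$ consist of one triple, with $R_\pi=X_\pi\times Z_\pi=R_0$. For each $1\le j\le l+1$ we build $\cP_j$ separately, visiting the cubes of $\cD(R_0)$ in order of decreasing size. At a cube $R$, let $U$ be the union of the product sets selected so far, for this $j$, at $R$ and its ancestors. If some $X\times Z\subset R$ satisfies
$$
|X||Z|\ge\gamma^j|R|\quad\text{and}\quad\int_{(X\times Z)\setminus U}F>2^j\alpha|X||Z|,
$$
add $(R,X,Z)$ to $\cP_j$, update $U$, and repeat. Each selection lowers $\int_{R\setminus U}F$ by at least $\alpha\gamma^j|R|$, so the process at $R$ stops. Let $U_j(R)$ be the final set $U$. Since $F\le1$, every product set $X\times Z\subset R$ satisfies
\begin{equation}\label{stop}
\int_{(X\times Z)\setminus U_j(R)}F\le2^j\alpha|X||Z|+\gamma^j|R| .
\end{equation}
Also $\cP_{l+1}=\emptyset$, because $2^{l+1}\alpha>1$.

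Property (i) holds by construction. For fixed $j$, the sets $(X\times Z)\setminus U$ that occur in the selections are pairwise disjoint, which gives the first part of (ii). Define
$$
e=\sum_{j=0}^l\gamma^{j+1}\sum_{\pi\in\cP_j}\chi_{R_\pi}.
$$
By (i), $\int e\le\gamma\sum_j\sum_{\pi\in\cP_j}|X_\pi||Z_\pi|\le2\gamma|R_0|$.

By the layer cake formula, it suffices to prove (iii) when $\varphi$ and $\psi$ are characteristic functions. Put $U_0(R)=R_0$. Since $U_{l+1}(R)=\emptyset$, every point of $R$ lies in $U_j(R)\setminus U_{j+1}(R)$ for some $0\le j\le l$. Hence
$$
\int_RF\Phi\le\sum_{j=0}^l\ \sum_{\pi\in\cP_j:\,R_\pi\supset R}\ \int_{(R\cap(X_\pi\times Z_\pi))\setminus U_{j+1}(R)}F\Phi .
$$
Now apply \eqref{stop}, with $j+1$ in place of $j$, to the product set $R\cap(X_\pi\times Z_\pi)\cap\{\Phi=1\}$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{sparse} and \ref{weights}}

In this section we take Theorem \ref{local} for granted.

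\begin{proof}[Proof of Theorem \ref{sparse}]
By \eqref{dyad} and monotone convergence, we may assume that $f,g\ge0$ are bounded and estimate $\sup A_Q(f,g)$ over the cubes $Q\in\cD$ with $\ell_Q\le2^N$, uniformly in $N$.

For $P\in\cD$, define the \emph{successors} of $P$ to be the maximal cubes $Q\in\cD(P)$ with
$$
(f^{r_1})_{3Q}>C_n(f^{r_1})_{3P}\quad\text{or}\quad(g^{r_2})_{3Q}>C_n(g^{r_2})_{3P}.
$$
By the weak type $(1,1)$ of $M$, we can fix $C_n>1$ so that they cover at most half of $P$. Let $\cS$ consist of the dyadic cubes of side $2^N$, their successors, the successors of these, and so on. Then $\cS$ is sparse. Let $\cF(P)$ be the family of cubes in $\cD(P)$ that lie in no successor of $P$. Every dyadic cube of side at most $2^N$ belongs to $\cF(P)$ for some $P\in\cS$. By H\"older's inequality with exponent $s/p$, it is therefore enough to prove that
\begin{equation}\label{corona}
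\Big\langle\sup_{Q\in\cF(P)}A_Q(f,g)\Big\rangle_{s,P}\le C\av f_{r_1,3P}\av g_{r_2,3P}.
\end{equation}

Since \eqref{range} always holds for $s=1$, we may assume that $s\ge1$. We may also assume that $f$ and $g$ vanish outside $3P$ and that both averages on the right of \eqref{corona} equal $1$. Then
\begin{equation}\label{above}
(f^{r_1})_J+(g^{r_2})_J\le C\quad\text{whenever }J\supset Q\in\cF(P).
\end{equation}
This is clear if $\ell_J>\ell_P$. Otherwise $J\subset3Q'$, where $Q'\in\cF(P)$ is the dyadic cube containing $Q$ with $\ell_J\le\ell_{Q'}<2\ell_J$.

Let $F_0=\{0<f\le1\}$ and $F_k=\{2^{k-1}<f\le2^k\}$ for $k\ge1$. Define the sets $G_m$ from $g$ in the same way, and put
$$
h_{k,m}=\sup_{Q\in\cF(P)}A_Q(\chi_{F_k},\chi_{G_m}).
$$
By \eqref{above}, Theorem \ref{local} applies to $\chi_{F_k}$ and $\chi_{G_m}$ with $\alpha_k=\min(1,C2^{-kr_1})$ and $\beta_m=\min(1,C2^{-mr_2})$. Together with \eqref{triv} it gives
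$$
\av{h_{k,m}}_{s,P}\le C(1+k+m)^5(\alpha_k\beta_m)^{1/s}\min(\alpha_k,\beta_m)^{1-1/s}.
$$
By \eqref{range}, there are $d_i\in(1/r_i,1]$ with $d_1+d_2=1+1/s$. Then $d_i\ge1/s$, and so
$$
\av{h_{k,m}}_{s,P}\le C(1+k+m)^5\alpha_k^{d_1}\beta_m^{d_2}.
$$
The left side of \eqref{corona} is at most $\sum_{k,m}2^{k+m}\av{h_{k,m}}_{s,P}$. This sum is bounded because $r_id_i>1$, and \eqref{sp} is proved.

Suppose now that $d=\frac1{r_1}+\frac1{r_2}-\frac1s>1$. Fix a unit vector $t$ and a small $\ve>0$. Let $f$ and $g$ be the characteristic functions of the balls of radius $C\ve$ about $at$ and $bt$, and let $u$ be that of the ball of radius $\ve$ about $0$. Then $\cB(f,g)\ge c\ve^n$ on the support of $u$, so the left side of \eqref{sp} is at least $c\ve^{n(1+p)}$. On the right, only cubes with $\ell_Q\ge c$ contribute. There are boundedly many of them of each size, and each gives at most $C(\ve^n/|Q|)^{1+pd}|Q|$. Thus the right side is at most $C\ve^{n(1+pd)}$, and \eqref{sp} fails as $\ve\to0$.
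\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}]
Define $s$ by $\frac1s=\frac1p-\frac1{t_0}$, so that $(s/p)'=t_0/p$. Let $\frac1{r_i}=\frac1{q_i}+\frac1{t_i}$, where $1<q_i<p_i$. If the $q_i$ are close enough to $p_i$, then $r_i>1$ and \eqref{range} holds. With $h_i=f_iv_i^{1/p_i}$, H\"older's inequality gives
$$
\av{f_i}_{r_i,3Q}\le\av{h_i}_{q_i,3Q}\av{v_i^{-1/p_i}}_{t_i,3Q}.
$$
As in \cite{DLP}, each sum in \eqref{sp} is therefore at most
$$
CK^p\sum_{Q\in\cS}\av{h_1}_{q_1,3Q}^p\av{h_2}_{q_2,3Q}^p|E_Q|\le CK^p\int_{\Rn}(M_{q_1}h_1)^p(M_{q_2}h_2)^p .
$$
It remains to use H\"older's inequality and the boundedness of $M_{q_i}$ on $L^{p_i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $1<p_1,p_2<\infty$, apply Theorem \ref{weights} with $u=v_1=v_2=1$ and large $t_i$. If one exponent is infinite, use $\cB(f,g)\le C\|g\|_\infty Mf$ or the symmetric bound.

For the converse we may assume that $p_1=1$. Let $f$ be the characteristic function of the unit ball and $g(x)=|x|^{-n/p_2}\chi_{\{1\le|x|\le N\}}$. Integrating over $t$ near $-a^{-1}x$, we find that $\cB(f,g)(x)\ge c|x|^{-n/p}$ for $C\le|x|\le N/C$. Hence $\|\cB(f,g)\|_p\ge c(\log N)^{1+1/p_2}$ for large $N$, while $\|g\|_{p_2}\le C(\log N)^{1/p_2}$.
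\end{proof}

\section{Proof of Theorem \ref{local}}

Throughout this section $0\le f,g\le1$. Fix an even smooth function $\phi$ with $\chi_{[-1/2,1/2]^n}\le\phi\le\chi_{[-1,1]^n}$, and set
$$
B_Q(x)=\chi_Q(x)\int_{\Rn}f(x+\ell_Qat)\,g(x+\ell_Qbt)\,\phi(t)^2\,dt .
$$
Then $0\le B_Q\le2^n$. Let $Q_0$ be a cube of side $1$. For $Q\in\cD(Q_0)$ with $\ell_Q\le1/4$, let $\widehat Q$ be its ancestor of side $4\ell_Q$. Let $\cG=\cG(Q_0)$ be the family of such $Q$ with $3Q\subset\widehat Q$. The two steps described in the introduction are as follows.

\begin{prop}\label{few}
Let $0<\delta\le1/2$. There are a family $\cS\subset\cG$ with $\sum_{Q\in\cS}|Q|\le C\delta^{-n-23}$ and a function $H\ge0$ with $\int_{Q_0}H\le C\delta$ such that
$$
B_Q(x)\le H(x)+\sup_{Q'\in\cS,\ Q'\supset Q}B_{Q'}(x)\qquad(x\in Q\in\cG).
$$
An empty supremum is understood to be $0$.
\end{prop}

\begin{prop}\label{log}
Let $0<\alpha,\beta\le1$, and let $l\ge1$ be an integer with $2^{-l}\le\alpha\beta$. Suppose that $\|f\|_1\le\alpha$ and that $g_J\le\beta$ for all $J$ in an increasing family $\cQ$. If $\cS\subset\cG$ satisfies $\sum_{Q\in\cS}|Q|\le2^l$ and $3Q\in\cQ$ for all $Q\in\cS$, then
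$$
\int\sup_{Q\in\cS}B_Q\le Cl^5\alpha\beta .
$$
\end{prop}

Let us first deduce Theorem \ref{local}. After a dilation and a translation, $\ell_P=1/8$ and $P\subset[2/3,1)^n$. We may replace $f$ by $f\chi_{3P}$, and then $\|f\|_1\le\alpha$. Let $\cQ$ be the family of all cubes that contain a member of $\cF$.

Each of the cubes $Q_0^i=[0,1)^n+i/3$, $i\in\{0,1,2\}^n$, contains $P$. At every scale, their dyadic grids are the translates of one grid by all multiples of a third of the side. So for $x\in Q\in\cF$ there is an $i$ such that $x$ lies in $\frac13I$ for some $I\in\cD(Q_0^i)$ of side $8\ell_Q$. Let $Q'\in\cD(I)$ be the cube of side $2\ell_Q$ containing $x$. Then
$$
Q'\in\cG(Q_0^i),\qquad A_Q(f,g)(x)\le B_{Q'}(x),\qquad Q\subset3Q'.
$$
In particular, $3Q''\in\cQ$ for every cube $Q''\supset Q'$.

For each $i$, apply Proposition \ref{few} with $\delta=\alpha\beta/2$, and keep only the cubes $Q''\in\cS$ with $3Q''\in\cQ$. Proposition \ref{log} applies to these with some $l\le C\log(2/\alpha\beta)$. Summing over $i$ proves Theorem \ref{local}.

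\subsection{Splitting by the size of the Fourier coefficients}
For a $\mathbb C^2$-valued function $h=(h_1,h_2)$ and $x\in Q\in\cG$, define
$$
V_Qh(x,\xi)=\int_{\Rn}\big(h_1(x+\ell_Qat),\,h_2(x-\ell_Qbt)\big)\phi(t)e^{-2\pi i\xi\cdot t}\,dt .
$$
This depends only on the restriction of $h$ to $\widehat Q$. By Plancherel's theorem,
\begin{equation}\label{planch}
\|V_Qh(x,\cdot)\|_2\le C\av h_{2,\widehat Q}.
\end{equation}
If $h(y)=(c_1,c_2)e^{2\pi i\lambda\cdot y}$, then
\begin{equation}\label{wave}
V_Qh(x,\xi)=e^{2\pi i\lambda\cdot x}\big(c_1\widehat\phi(\xi-\ell_Qa^T\lambda),\ c_2\widehat\phi(\xi+\ell_Qb^T\lambda)\big).
\end{equation}
Summing over $\lambda\in(4\ell_Q)^{-1}\mathbb Z^n$, we get a constant $C_0\ge1$ such that
\begin{equation}\label{unif}
|V_Qh(x,\xi)|\le C_0\sup_\lambda|c_\lambda|
\end{equation}
whenever $h\in L^2(\widehat Q)$ has the Fourier series $\sum_\lambda c_\lambda e^{2\pi i\lambda\cdot y}$ on $\widehat Q$.

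Choose a smooth $\omega\ge0$ supported in $[2^{n+1},2^{n+3}]$ with $\sum_{j\in\mathbb Z}\omega(2^jt)=1$ for $t>0$. For $j\ge0$ and $\zeta\in\mathbb C^2$, put $\Psi_j(\zeta)=\zeta_1\zeta_2\,\omega(2^j|\zeta|)$. From now on we write $\ve=2^{-j}$. The function $\Psi_j$ vanishes for $|\zeta|\le2\ve$, and
\begin{equation}\label{psi}
|\Psi_j|\le C\ve^2,\qquad|\Psi_j(\zeta)-\Psi_j(\zeta')|\le C\min(\ve,|\zeta|+|\zeta'|)\,|\zeta-\zeta'| .
\end{equation}
Define
$$
B_Q^jh(x)=\chi_Q(x)\int_{\Rn}\Psi_j(V_Qh(x,\xi))\,d\xi .
$$
Let $\vec f=(f,g)$. By Parseval's identity, $B_Q(x)$ is the integral in $\xi$ of the product of the two components of $V_Q\vec f(x,\xi)$. Since $|V_Q\vec f\,|\le2^{n+1}$, it follows that
\begin{equation}\label{levels}
B_Q=\sum_{j\ge0}B_Q^j\vec f,\qquad|B_Q^j\vec f\,|\le C,
\end{equation}
where the bound comes from \eqref{planch}.

In the next three lemmas $j\ge0$ and $0<\eta\le1$ are fixed. The first deals with a single scale.

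\begin{lemma}\label{single}
For each $Q\in\cG$ there is a function $G_Q\ge0$ such that $|B^j_Q\vec f\,|\le C\eta+G_Q$ and $\int G_Q^2\le C\eta^{-n}\ve^2|Q|$.
\end{lemma}

\begin{proof}
By scaling, assume that $\ell_Q=1$. Put
$$
W(y,\xi)=\int\big(f(at)\phi(t-a^{-1}y),\ g(-bt)\phi(t+b^{-1}y)\big)e^{-2\pi i\xi\cdot t}\,dt .
$$
The components of $V_Q\vec f(x,\xi)$ are those of $W(x,\xi)$ multiplied by $e^{2\pi i\xi\cdot a^{-1}x}$ and $e^{-2\pi i\xi\cdot b^{-1}x}$, respectively. Hence $B_Q^j\vec f(x)=G(x,x)$ on $Q$, where
$$
G(y,x)=\int\Psi_j(W(y,\xi))\,e^{2\pi i\xi\cdot(a^{-1}-b^{-1})x}\,d\xi .
$$
We have $\|W(y,\cdot)\|_2\le C$ and $\|W(y,\cdot)-W(y',\cdot)\|_2\le C|y-y'|$. The matrix $a^{-1}-b^{-1}=a^{-1}(b-a)b^{-1}$ is invertible. So \eqref{psi}, Plancherel's theorem and the Cauchy--Schwarz inequality give
$$
\|G(y,\cdot)\|_2\le C\ve,\qquad|G(y,x)-G(y',x)|\le C|y-y'| .
$$
Take $G_Q=\chi_Q\max_y|G(y,\cdot)|$, where $y$ runs over an $\eta$-net of $Q$ with at most $C\eta^{-n}$ points.
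\end{proof}

The second lemma will be applied to trigonometric polynomials.

\begin{lemma}\label{blocks}
Let $N=2C_0^2\eta^{-3}\ve^{-2}$, and let $\Xi\subset\Rn$ have at most $N$ points. The nonnegative integers can be partitioned into at most $C\eta^{-5}\ve^{-1}$ intervals, called blocks, with the following property. For any $c_\lambda\in\mathbb C^2$ with $\sum_{\lambda\in\Xi}|c_\lambda|\le N$, the numbers
$$
S_k=\int_{\Rn}\Psi_j\Big(\sum_{\lambda\in\Xi}c_\lambda\widehat\phi(\xi-2^{-k}\lambda)\Big)d\xi
$$
satisfy $|S_k-S_{k'}|\le C\eta$ whenever $k$ and $k'$ lie in the same block.
\end{lemma}

\begin{proof}
Since $\widehat\phi$ decays rapidly, there is $D\ge1$ with $D^n\le CN^{1/4}$ such that $|\widehat\phi(\xi)|\le N^{-3}$ for $|\xi|\ge D$. For $d>0$, join two points of $\Xi$ when their distance is at most $d$. Call the connected components of this graph $d$-components, and let $m(d)$ be their number. The function $m$ is nonincreasing and at most $N$. Hence, by telescoping, the numbers
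$$
\nu_k=m(2^kN^{-4})-m(2^{k+2}D)\ge0
$$
satisfy $\sum_k\nu_k\le CN\log N$.

Let $\nu=\eta D^{-n}\ve^{-2}$. Starting from $0$, take the longest run of integers on which $\sum\nu_k\le\nu$ (it may be empty), then a single integer, and repeat. These are the blocks. Their number is at most
$$
1+\frac2\nu\sum_k\nu_k\le C\eta^{-4}N^{1/3}\le C\eta^{-5}\ve^{-1}.
$$

Let $k<k'$ lie in one block. Call the $2^kN^{-4}$-components \emph{groups}. Each group has diameter at most $2^kN^{-3}$. A group is \emph{isolated} if it is also a $2^{k'+2}D$-component. Since
$$
m(2^kN^{-4})-m(2^{k'+2}D)\le\nu_k+\dots+\nu_{k'}\le\nu,
$$
at most $2\nu$ groups are not isolated.

Pick a point $\lambda_\Gamma$ in each group $\Gamma$, and put $c_\Gamma=\sum_{\lambda\in\Gamma}c_\lambda$. Fix $i\in\{k,k'\}$, and let $O_\Gamma$ be the ball of radius $2D$ about $2^{-i}\lambda_\Gamma$. Then $|\widehat\phi(\xi-2^{-i}\lambda)|\le N^{-3}$ for $\lambda\in\Gamma$ and $\xi\notin O_\Gamma$. As $N^{-2}\le\ve$, the integrand in $S_i$ vanishes outside these balls. By \eqref{psi}, the balls of the groups that are not isolated contribute at most $C\nu D^n\ve^2=C\eta$.

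If $\Gamma$ is isolated, then $O_\Gamma$ meets no other ball, and on it
$$
\sum_{\lambda\in\Xi}c_\lambda\widehat\phi(\xi-2^{-i}\lambda)=c_\Gamma\widehat\phi(\xi-2^{-i}\lambda_\Gamma)+O(N^{-2}).
$$
There are at most $N$ groups, so by \eqref{psi} these errors contribute at most $CD^n\ve/N\le C\eta$. Thus
$$
S_i=\sum_{\Gamma\text{ isolated}}\ \int_{|\xi|\le2D}\Psi_j\big(c_\Gamma\widehat\phi(\xi)\big)\,d\xi+O(\eta).
$$
The sum is the same for $i=k$ and $i=k'$.
\end{proof}

\begin{lemma}\label{stable}
There are a set $\Omega_j\subset Q_0$ and a family $\cS_j\subset\cG$ with
$$
|\Omega_j|\le2\eta,\qquad\sum_{Q\in\cS_j}|Q|\le C\eta^{-7}\ve^{-1},
$$
and with the following property. Every $Q\in\cG$ with $Q\not\subset\Omega_j$ lies in a cube $Q^*\in\cS_j$ such that
$$
|B_Q^j\vec f-B^j_{Q'}\vec f\,|\le C\eta\quad\text{on }Q
$$
whenever $Q'\in\cG$ and $Q\subset Q'\subset Q^*$.
\end{lemma}

\begin{proof}
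Put $\tau=\eta\ve/C_0$. We attach a $\mathbb C^2$-valued trigonometric polynomial $\Pi_I$ to each $I\in\cD(Q_0)$, from the top down. Let $\Pi$ be the polynomial of the parent of $I$, with $\Pi=0$ if $I=Q_0$. Expand $\vec f-\Pi$ in its Fourier series on $I$, and let $\Delta_I$ be the sum of the terms whose coefficients have modulus greater than $\tau$. If $I=Q_0$ or $\av{\Delta_I}_{2,I}>\eta$, call $I$ \emph{marked} and set $\Pi_I=\Pi+\Delta_I$. Otherwise set $\Pi_I=\Pi$. In both cases, on $I$,
\begin{equation}\label{three}
\vec f=\Pi_I+h+h',
\end{equation}
where $\av h_{2,I}\le\eta$ and all Fourier coefficients of $h'$ on $I$ have modulus at most $\tau$.

At a marked cube, $\int_I|\vec f-\Pi_I|^2=\int_I|\vec f-\Pi|^2-\int_I|\Delta_I|^2$. Summing over generations, we obtain
$$
\sum_{I\text{ marked}}\int_I|\Delta_I|^2\le2,\qquad\text{and so}\qquad\sum_{I\text{ marked}}|I|\le3\eta^{-2}.
$$
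Let $\Omega_j$ be the set where $\sum_{I\text{ marked}}\av{\Delta_I}_{2,I}^2\chi_I>1/\eta$. Then $|\Omega_j|\le2\eta$.

Let $J\not\subset\Omega_j$ be marked. By Parseval's identity for each $\Delta_I$, the polynomial $\Pi_J$ has at most $\eta^{-1}\tau^{-2}$ terms, and the moduli of its coefficients add up to at most $\eta^{-1}\tau^{-1}$. Apply Lemma \ref{blocks} to the set of points $a^T\lambda$ and $-b^T\lambda$, where $\lambda$ runs over the frequencies of $\Pi_J$. We call the resulting blocks the blocks of $J$. By \eqref{wave},
\begin{equation}\label{poly}
|B^j_Q\Pi_J(x)-B^j_{Q'}\Pi_J(x)|\le C\eta\qquad(x\in Q\cap Q')
\end{equation}
if $\ell_Q=2^{-k}$ and $\ell_{Q'}=2^{-k'}$ with $k,k'$ in one block of $J$.

Next we show that
\begin{equation}\label{approx}
|B_Q^j\vec f(x)-B_Q^j\Pi_{\widehat Q}(x)|\le C\eta\qquad(x\in Q\in\cG).
\end{equation}
Use \eqref{three} with $I=\widehat Q$, and regard the transforms $V_Q$ at $x$ as functions of $\xi$. By \eqref{planch} and \eqref{unif}, $\|V_Qh\|_2\le C\eta$ and $|V_Qh'|\le\eta\ve$. The set
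$$
E=\{|V_Q\vec f\,|>\ve/2\}\cup\{|V_Qh|>\ve/2\}
$$
has measure at most $C\ve^{-2}$. Outside $E$, both $\Psi_j(V_Q\vec f\,)$ and $\Psi_j(V_Q\Pi_{\widehat Q})$ vanish. By \eqref{psi}, the left side of \eqref{approx} is at most
$$
C\ve\int_E\big(|V_Qh|+|V_Qh'|\big)\le C\ve\big(\eta|E|^{1/2}+\eta\ve|E|\big)\le C\eta .
$$

Now sort the cubes $Q\in\cG$, $Q\not\subset\Omega_j$, into classes. The class of $Q$ is given by the smallest marked cube $J\supset\widehat Q$, together with the block of $J$ that contains $\log_2(1/\ell_Q)$. Note that $\Pi_{\widehat Q}=\Pi_J$. Let $\cS_j$ consist of the maximal cubes of each class. Those of one class are disjoint and lie in $J$, so
$$
\sum_{Q\in\cS_j}|Q|\le C\eta^{-5}\ve^{-1}\sum_{J\text{ marked}}|J|\le C\eta^{-7}\ve^{-1}.
$$
Given $Q$, let $Q^*\supset Q$ be maximal in its class. Every $Q'\in\cG$ between $Q$ and $Q^*$ belongs to the same class. The lemma now follows from \eqref{poly} and \eqref{approx}.
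\end{proof}

\subsection{Proof of Proposition \ref{few}}
Let $H_j=\sup_{Q\in\cG}|B_Q^j\vec f\,|$. Apply Lemmas \ref{single} and \ref{stable} with $\eta=\ve^{1/(n+9)}$. Using the bound in \eqref{levels} on $\Omega_j$, we get
$$
H_j\le C\eta+C\chi_{\Omega_j}+\Big(\sum_{Q\in\cS_j}G_Q^2\Big)^{1/2}.
$$
Therefore
\begin{equation}\label{decay}
\int_{Q_0}H_j\le C\eta+C(\eta^{-n-7}\ve)^{1/2}\le C2^{-j/(n+9)}.
\end{equation}

Let $j_0$ be the largest integer with $2^{-j_0}\ge\delta^{n+9}$. For $0\le j\le j_0$ apply Lemma \ref{stable} again, now with $\eta=\delta^2$. Let $\cS$ and $\Omega$ be the unions of the resulting families and sets. Then
$$
\sum_{Q\in\cS}|Q|\le C\delta^{-14}2^{j_0}\le C\delta^{-n-23},\qquad|\Omega|\le2(j_0+1)\delta^2\le C\delta .
$$
Let $Q\in\cG$ and $x\in Q\setminus\Omega$. Lemma \ref{stable} gives one cube $Q^*$ for each $j\le j_0$. Let $Q'\in\cS$ be the smallest of them. It lies between $Q$ and each of these cubes, so by \eqref{levels},
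$$
|B_Q(x)-B_{Q'}(x)|\le C(j_0+1)\delta^2+2\sum_{j>j_0}H_j(x).
$$
By \eqref{decay}, we can take $H=C\delta+2^n\chi_\Omega+2\sum_{j>j_0}H_j$. \qed

\subsection{Proof of Proposition \ref{log}}
We may assume that $Q_0=[0,1)^n$ and that $\cS$ is finite. The matrices $\theta=ab^{-1}$ and $\sigma=\theta-\mathrm{Id}$ are invertible and commute. Since $\theta-\sigma=\mathrm{Id}$, there is a constant $\kappa\ge1$ such that, for every cube $J$ and all $x,z,y\in\Rn$,
\begin{equation}\label{kappa}
x+\theta y\in5J\ \text{ and }\ z+\sigma y\in5J\quad\Longrightarrow\quad\theta z-\sigma x\in\kappa J .
\end{equation}
Indeed, $\theta z-\sigma x=\theta(z+\sigma y)-\sigma(x+\theta y)$.

The set where $\sum_{Q\in\cS}\chi_{3\kappa Q}>2^{2l}$ has measure at most $C2^{-l}\le C\alpha\beta$. As $B_Q\le2^n$, we may discard the cubes contained in it. The remaining family, still called $\cS$, satisfies
\begin{equation}\label{overlap}
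\sum_{Q\in\cS}\chi_{\kappa Q}\le2^{2l}.
\end{equation}
To see this, consider the cubes $Q\in\cS$ for which $\kappa Q$ contains a given point. A smallest one lies in $3\kappa Q$ for all of them, and it was not discarded.

Choose pairwise disjoint sets $E_Q\subset Q$ with $\sup_{Q\in\cS}B_Q=\sum_{Q\in\cS}B_Q\chi_{E_Q}$. Put $F(x,z)=f(\theta z-\sigma x)$. The substitution $z=x+\ell_Qbt$ gives
$$
\Lambda:=\int\sup_{Q\in\cS}B_Q\le C\sum_{Q\in\cS}\frac1{|Q|}\int_{E_Q}\int_{3Q}F(x,z)g(z)\,dz\,dx .
$$
Since $F(x+\theta y,z+\sigma y)=F(x,z)$, we may translate and then average over $y\in Q_0$. This yields
\begin{equation}\label{lift}
\Lambda\le C\int_{Q_0}\sum_{Q\in\cS}\frac1{|Q|}\Big(\int_{\R^{2n}}F\,\Phi_{Q,y}\Big)dy,
\end{equation}
where
$$
\Phi_{Q,y}(x,z)=\chi_{E_Q}(x+\theta y)\,(g\chi_{3Q})(z+\sigma y).
$$

Let $R_0=[-2^m,2^m)^{2n}$. We choose $m=m(n,a,b)$ so large that $R_0$ contains the supports of all the $\Phi_{Q,y}$ and that $F_{R_0}\le\alpha$. The latter is possible because $\int F(x,z)\,dz\le\alpha/|\det\theta|$ for every $x$. Apply Lemma \ref{rect} with $\gamma=2^{-3l}$.

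For fixed $Q$ and $y$, sum inequality (iii) of that lemma over the cubes $R\in\cD(R_0)$ of side $\ell_Q$ that meet $\{\Phi_{Q,y}\ne0\}$. These cubes lie in
$$
W_{Q,y}=(5Q-\theta y)\times(5Q-\sigma y).
$$
Inserting the result in \eqref{lift}, we get
\begin{equation}\label{split}
\Lambda\le C\alpha\sum_{j=0}^l2^j\sum_{\pi\in\cP_j}T_\pi+C\int_{Q_0}\sum_{Q\in\cS}\frac1{|Q|}\Big(\int_{W_{Q,y}\cap R_0}e\Big)dy,
\end{equation}
where
$$
T_\pi=\int_{Q_0}\ \sum_{Q\in\cS:\,\ell_Q\le\ell_{R_\pi}}\frac1{|Q|}\Big(\int_{X_\pi\times Z_\pi}\Phi_{Q,y}\Big)dy .
$$
By \eqref{kappa} and the invertibility of $\theta$,
$$
\frac1{|Q|}\int\chi_{W_{Q,y}}(x,z)\,dy\le C\chi_{\kappa Q}(\theta z-\sigma x).
$$
Hence, by \eqref{overlap}, the last term in \eqref{split} is at most $C2^{2l}\int e\le C2^{-l}\le C\alpha\beta$. In view of Lemma \ref{rect}(ii), it remains to prove that
\begin{equation}\label{rankone}
T_\pi\le Cl^4\beta\,|X_\pi||Z_\pi| .
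\end{equation}

Write $X,Z$ for $X_\pi,Z_\pi$, and let $\ell$ be the side of $R_\pi$. Put $\tau=\beta\gamma^l$. Then $1\le\log(1/\tau)\le Cl^2$, and Lemma \ref{rect}(i) gives
\begin{equation}\label{tau}
\tau\ell^n\le\beta\min(|X|,|Z|).
\end{equation}
Suppose that $\ell_Q\le\ell$ and $\Phi_{Q,y}(x,z)\ne0$ at some $(x,z)\in R_\pi$. Then
$$
x-z+y=(x+\theta y)-(z+\sigma y)\in[-2\ell,2\ell]^n.
$$
So only the points $y$ in a cube $Y$ of side $6\ell$ contribute to $T_\pi$. Since the sets $E_Q$ are disjoint and $3Q\in\cQ$,
$$
T_\pi\le3^n\int_Y\Big(\int_{X+\theta y}M_\cQ(g\chi_{Z+\sigma y})\Big)dy .
$$
Apply Lemma \ref{FSlem} with $\varphi=g\chi_{Z+\sigma y}$ and $w=\chi_{X+\theta y}$. We obtain
\begin{equation}\label{first}
T_\pi\le C\tau\ell^n|X|+Cl^2\int_Z\int_Yg(z+\sigma y)\,M_\cQ(\chi_{X+\theta y})(z+\sigma y)\,dy\,dz .
\end{equation}

Fix $z$, and let $X^z=\theta z-\sigma X$, so that $|X^z|=|\det\sigma||X|$. Let $J\in\cQ$ contain $z+\sigma y$. By \eqref{kappa}, if $x\in X$ and $x+\theta y\in J$, then $\theta z-\sigma x\in X^z\cap\kappa J$. Thus $|J\cap(X+\theta y)|\le C|X^z\cap\kappa J|$. Since $\kappa J\in\cQ$, it follows that
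$$
M_\cQ(\chi_{X+\theta y})(z+\sigma y)\le CM_\cQ(\chi_{X^z})(z+\sigma y).
$$
The set $X^z$ does not depend on $y$. So the inner integral in \eqref{first} is at most $C\int M_\cQ(\chi_{X^z})\,w$, where $w=g\chi_{z+\sigma Y}$. Here $\int w\le C\ell^n$, and $M_\cQ w\le\beta$ by the hypothesis on $g$. A second application of Lemma \ref{FSlem} bounds the inner integral by $C\tau\ell^n+Cl^2\beta|X|$. Therefore
$$
T_\pi\le C\tau\ell^n|X|+Cl^2\tau\ell^n|Z|+Cl^4\beta|X||Z| .
$$
By \eqref{tau} this gives \eqref{rankone}. Proposition \ref{log}, and with it Theorem \ref{local}, is proved. \qed

\section{Proof of Theorem \ref{ergodic}}

We use Calder\'on's transference argument \cite{Cal}. We may assume that $q<\infty$. Given nonnegative sequences $\varphi,\psi$ on $\mathbb Z$, extend them to $\R$ as functions that are constant on each interval $[m-\frac12,m+\frac12)$. If $|x-m|<\frac14$ and $|t-k|<(4\max(|a|,|b|))^{-1}$, then
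$$
\varphi(x+at)\psi(x+bt)=\varphi(m+ak)\psi(m+bk).
$$
Hence Theorem \ref{main}, with $n=1$ and $p_1=p_2=q$, gives
$$
\sum_{m\in\mathbb Z}\Big(\sup_N\frac1N\sum_{k=1}^N\varphi(m+ak)\psi(m+bk)\Big)^{q/2}\le C\|\varphi\|_{\ell^q}^{q/2}\|\psi\|_{\ell^q}^{q/2}.
$$

Denote the averages in the theorem by $\mathcal A_N(f,g)$. Fix positive integers $N_0$ and $L$. Apply the last inequality to $\varphi(m)=|f(T^mx)|$ and $\psi(m)=|g(T^mx)|$, both cut off to $|m|\le L+(|a|+|b|)N_0$. On the left keep only $|m|\le L$ and $N\le N_0$. Integrate in $x$, use the Cauchy--Schwarz inequality on the right, and divide by $2L+1$. Letting $L\to\infty$ and then $N_0\to\infty$, we obtain
\begin{equation}\label{ergmax}
\big\|\sup_N|\mathcal A_N(f,g)|\big\|_{q/2}\le C\|f\|_q\|g\|_q .
\end{equation}

Let $\tilde f$ and $\tilde g$ be bounded. By Bourgain's theorem \cite{B2}, $\mathcal A_N(\tilde f,\tilde g)$ converges almost everywhere. Bilinearity and \eqref{ergmax} then give
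$$
\Big\|\limsup_{N,N'\to\infty}|\mathcal A_N(f,g)-\mathcal A_{N'}(f,g)|\Big\|_{q/2}\le C\big(\|f-\tilde f\|_q\|g\|_q+\|\tilde f\|_q\|g-\tilde g\|_q\big).
$$
The right side tends to $0$ as $\tilde f\to f$ and $\tilde g\to g$ in $L^q$. Thus $\mathcal A_N(f,g)$ converges almost everywhere. \qed

\end{document}
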